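\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\diag}{diag}

\title{\bf \Large Simply Connected Spherical Membranes:\\ P\'olya's Inequalities and the Optimality of the Hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

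\begin{abstract}
We study the Dirichlet eigenvalues $\lambda_k$ and the Neumann eigenvalues $\mu_k$ of a simply connected
domain $\Omega$ in the unit sphere. P\'olya's inequalities $\mu_k \le 4\pi k/|\Omega| \le \lambda_k$, which
Tang and Wang recently proved for simply connected planar domains, can fail on the sphere. We show that
they hold whenever $4\pi k/|\Omega|$ is an eigenvalue $\ell(\ell+1)$ of the sphere, and that they hold for
every $k$ after rounding to such an eigenvalue. The planar inequalities follow in the limit
$\ell \to \infty$. In contrast to the planar bounds, the spherical ones are attained, and this lets us
solve infinitely many shape optimization problems for higher eigenvalues. Among simply connected domains of
area $2\pi$, the hemisphere minimizes $\lambda_k$ if and only if $k$ is a triangular number
$1,3,6,10,\ldots$, and it maximizes $\mu_k$ for exactly the same indices. In particular, the analogue of
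the conjecture that the disk minimizes $\lambda_3$ is true in this class. The proof rests on an energy
identity for a finite system of Cauchy--Riemann operators and on the index formula for Toeplitz operators.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction} \label{sec:intro}

In two recent preprints, Tang and Wang proved P\'olya's eigenvalue conjecture for simply connected planar
domains \cite{TW1,TW2}. We consider the corresponding question on the unit sphere $\Sph$, together with a
shape optimization problem that turns out to be closely tied to it. Thus our subject is the equation
\begin{equation} \label{helmholtz}
\Delta_{\Sph} u + \Lambda u = 0
\end{equation}
in a domain $\Omega \subset \Sph$ of area $|\Omega|$. We write $\lambda_1 \le \lambda_2 \le \cdots$ for its
Dirichlet eigenvalues and $0 = \mu_0 < \mu_1 \le \cdots$ for its Neumann eigenvalues, repeated according to
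multiplicity.

For a smooth domain, Weyl's law says that $\lambda_k$ and $\mu_k$ are both asymptotic to $4\pi k/|\Omega|$.
P\'olya's conjecture is that in the plane this quantity separates the two spectra:
\begin{equation} \label{polya}
\mu_k(\Omega) \le \frac{4\pi k}{|\Omega|} \le \lambda_k(\Omega) \quad \mbox{for every } k \ge 1 .
\end{equation}
On the sphere, \eqref{polya} cannot hold for all simply connected domains. If $\Omega$ is the complement
of a small cap, then $\lambda_1$ is near $0$ and $\mu_1$ is near $2$, while $4\pi/|\Omega|$ is near $1$.
The obstruction is that the spectrum of the sphere itself consists of the widely spaced numbers
$\ell(\ell+1)$.

Our first main result, Theorem \ref{t.general}, shows that rounding to these numbers is enough to restore
the inequalities. For a simply connected $\Omega \subset \Sph$ and positive integers $k$ and $\ell$,
\begin{align}
\ell(\ell+1) \le \frac{4\pi k}{|\Omega|} \quad &\mbox{implies} \quad \lambda_k(\Omega) \ge \ell(\ell+1) ,
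\label{intro-D} \\
\ell(\ell+1) \ge \frac{4\pi k}{|\Omega|} \quad &\mbox{implies} \quad \mu_k(\Omega) \le \ell(\ell+1) .
\label{intro-N}
\end{align}
The domain can be arbitrarily large; in particular, it need not lie in a hemisphere. No regularity of
$\partial\Omega$ is needed for \eqref{intro-D}, and a Lipschitz boundary is more than enough for
\eqref{intro-N}. Applied to very small domains, these bounds give \eqref{polya} in the plane
(Remark \ref{r.planar}).

There is an important difference between the two geometries. The inequalities of \cite{TW1,TW2} are strict,
so they do not identify an optimal domain for any eigenvalue. Ours become equalities for the hemisphere
$\Sph_+$. It is therefore natural to ask for which $k$ the hemisphere minimizes $\lambda_k$, or maximizes
$\mu_k$, among simply connected domains of area $2\pi$. Our second main result, Theorem \ref{t.hemisphere},
answers this question completely: in both cases the hemisphere is optimal exactly when
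\begin{equation} \label{triangular}
k = \frac{\ell(\ell+1)}{2} \quad \mbox{for some integer } \ell \ge 1 ,
\end{equation}
and the optimal value is then $2k$. As far as we know, no domain of prescribed area in the plane or the sphere
had previously been proved optimal for $\lambda_k$ or $\mu_k$ with $k \ge 3$, even among simply connected
competitors.

We now indicate how the proof goes. Take $\Lambda = \ell(\ell+1)$. A spherical harmonic of degree $\ell$ can
be differentiated $\ell$ times in the complex direction, and the next derivative vanishes. The relations
between these derivatives define a finite system of Cauchy--Riemann operators. We apply these operators to
\emph{arbitrary} vector-valued functions, and we find an energy identity with just one undifferentiated bulk
term. Its boundary term is the quadratic form of a first-order ordinary differential operator along
$\partial\Omega$. We give this term a sign by restricting the boundary values to half of that operator's
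spectrum. The result is a Riemann--Hilbert problem, whose index is controlled by the Weyl term
$\Lambda|\Omega|/4\pi$. In the Dirichlet case, its solvability conditions are constraints under which
the Rayleigh quotient is at least $\Lambda$. In the Neumann case, its solutions are test functions whose
Rayleigh quotient is at most $\Lambda$.

Here is how this work relates to the literature.

\begin{itemize}

\item P\'olya proved the Dirichlet half of \eqref{polya} for domains that tile the plane \cite{Pol}.
Filonov, Levitin, Polterovich and Sher proved both halves for the disk \cite{FLPS}. The work closest to
ours is that of Tang and Wang, who treated all bounded simply connected planar domains in the Dirichlet
case \cite{TW1} and the Lipschitz ones in the Neumann case \cite{TW2}. The idea of associating with the
Helmholtz equation a unitary transport along the boundary, and of comparing its eigenphases with the Weyl
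term, is theirs; the boundary operators used here are spherical counterparts of that construction. They
relate eigenvalues to crossings of eigenphases by means of the Dirichlet-to-Neumann map. We use instead a
transport of finite rank, and we reach the spectrum through an energy inequality in the interior.

\item It has long been known that the hemisphere itself satisfies \eqref{polya}; see B\'erard and Besson
\cite{BB}, and see \cite{FMS} for P\'olya-type inequalities on spheres, hemispheres and wedges. For general
spherical domains there are estimates for \emph{averages} of eigenvalues \cite{Str,IL,BLPS}. These do not
give the sharp leading constant for individual eigenvalues.

\item The case $k=1$ of the optimization problem is classical; see Sperner \cite{Spe} for the Dirichlet
condition and Bandle \cite{Ban} for the Neumann condition. Sharp bounds for $\mu_2$ are in \cite{BH} for the
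plane and \cite{BMN} for the sphere. It is a well-known open problem whether the disk minimizes $\lambda_3$
in the plane \cite{Hen}, and Berger showed that it is not even a local minimizer of $\lambda_k$ unless
$k \in \{1,3\}$ \cite{Ber}. Our negative result for the hemisphere is proved, like hers, by perturbing the
boundary. The positive result shows that the hemisphere behaves very differently from the disk.

\item Our tools have classical sources. The ladder of derivatives is the spin-weighted calculus of Newman
and Penrose \cite{NP}. The energy identity is of Bochner--Kodaira type, and in the Dirichlet case we use it
in the manner of H\"ormander's $L^2$ estimates \cite{Hor}. The spectral boundary condition is that of Atiyah,
Patodi and Singer \cite{APS}. Bounding a Morse index by the dimension of a space of holomorphic sections is
familiar from the theory of minimal surfaces, see for example \cite{EM}.
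\end{itemize}

The paper is organized as follows. Section \ref{sec:smooth} proves our estimates for the eigenvalue counting
functions of a smooth disk of curvature one; it contains all the essential ideas. Section \ref{sec:rough}
deduces \eqref{intro-D} and \eqref{intro-N} by approximation. Section \ref{sec:design} treats the shape
optimization problem, and it ends with some questions that we do not settle, notably uniqueness and the
case of domains with holes.

\section{Analysis on a smooth disk} \label{sec:smooth}

In this section the domain is represented conformally on the unit disk, with a metric that is smooth up to the
boundary. We state the result in Section \ref{subsec:statement}. Sections \ref{subsec:ladder} and
\ref{subsec:boundary} develop the interior and boundary parts of the argument, and Section
\ref{subsec:proof} combines them.

\subsection{Notation and a statement of the counting estimates} \label{subsec:statement}

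Let $\DD \subset \CC$ be the unit disk, with Lebesgue measure $dx$ and polar coordinates $z = re^{i\theta}$.
We write $\partial = \partial/\partial z$ and $\dbar = \partial/\partial \overline z$, so that the Euclidean
Laplacian is $\Delta = 4\partial\dbar$. The symbol $\oint$ denotes integration over $\partial\DD$ with respect to
$d\theta$. Functions are complex-valued, and $\langle a,b\rangle = \sum_n a_n \overline{b}_n$ for vectors.

Fix a real function $\varphi \in C^\infty(\overline{\DD})$ such that
\begin{equation} \label{liouville}
-\Delta \varphi = e^{2\varphi} .
\end{equation}
This says that the metric $e^{2\varphi}|dz|^2$ has curvature one. It holds, in particular, for the pullback of
the round metric under a conformal map from a neighborhood of $\overline\DD$ into $\Sph$. The area element is
$dA = e^{2\varphi}dx$, and we write $\|u\|^2 = \int_\DD |u|^2\,dA$. Since the Dirichlet integral is conformally
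invariant, the eigenvalues of this surface are the min-max values of
$\int_\DD |\nabla u|^2 dx \, / \, \|u\|^2$ on $H^1_0(\DD)$ or on $H^1(\DD)$. Let $N_D(\Lambda)$ and
$N_N(\Lambda)$ be the numbers of Dirichlet and Neumann eigenvalues in the closed interval $[0,\Lambda]$.

\begin{theorem} \label{t.smooth}
Let $\varphi$ satisfy \eqref{liouville}, let $\ell \ge 1$ be an integer, and set
\begin{equation} \label{weyl-term}
\Lambda = \ell(\ell+1), \qquad W = \frac{\Lambda}{4\pi}\int_\DD dA .
\end{equation}
Then
$$
N_D(\Lambda) \le W < N_N(\Lambda) .
$$
\end{theorem}

The notation \eqref{weyl-term} will be used for the rest of this section.

\subsection{The ladder operators} \label{subsec:ladder}

We shall need two versions of one construction, distinguished by a parameter $m \in \{0,1\}$. The choice
$m=1$ serves for the Dirichlet problem and $m=0$ for the Neumann problem.

Consider vectors $w = (w_m,\ldots,w_\ell)$, with standard basis $e_m,\ldots,e_\ell$. Define matrices $S$ and $B$
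by
$$
S e_n = n e_n, \qquad B e_n = b_n e_{n+1}, \qquad b_n = \sqrt{\Lambda - n(n+1)} .
$$
Note that $b_n > 0$ for $n<\ell$, while $b_\ell = 0$ and so $Be_\ell = 0$. Let $P_m$ be the orthogonal
projection onto $e_m$. Then
\begin{equation} \label{algebra}
[S,B] = B, \qquad 2S + B^*B - BB^* = \Lambda P_m, \qquad \tr S = \Lambda/2 .
\end{equation}
To check the middle relation, observe that its left side is diagonal. The entry in position $m$ is
$2m + b_m^2$, which equals $\Lambda$ for both values of $m$. The entry in position $n>m$ is
$2n + b_n^2 - b_{n-1}^2 = 0$.

Our Cauchy--Riemann operators are
\begin{equation} \label{operators}
\Dbar = \dbar + \Gamma, \qquad D = \partial - \Gamma^*, \qquad \mbox{where} \quad
\Gamma = (\dbar\varphi) S - \tfrac12 e^{\varphi} B .
\end{equation}
In components, with the convention $w_{m-1} = w_{\ell+1} = 0$,
\begin{align}
(\Dbar w)_n &= \dbar w_n + n(\dbar\varphi) w_n - \tfrac12 e^\varphi b_{n-1} w_{n-1} , \label{comp-Dbar} \\
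(D w)_n &= \partial w_n - n(\partial\varphi) w_n + \tfrac12 e^\varphi b_{n} w_{n+1} . \label{comp-D}
\end{align}
(For orientation: if $w_0$ is a spherical harmonic of degree $\ell$, then its suitably normalized complex
derivatives $w_1,\ldots,w_\ell$ make all the expressions \eqref{comp-D} vanish. We will not need this fact.)

The operators $\Dbar$ and $D$ can be reduced explicitly to $\dbar$ and $\partial$. Let
$$
G = \exp(-\varphi S) \, \exp\bigl(-2(\partial\varphi) B\bigr) .
$$
By \eqref{liouville} we have $\dbar(-2\partial\varphi) = \frac12 e^{2\varphi}$, and by \eqref{algebra} we have
$\exp(-\varphi S)B = e^{-\varphi}B\exp(-\varphi S)$. Hence $\dbar G = -\Gamma G$, and taking adjoints gives
$\partial G^* = -G^*\Gamma^*$. Therefore
\begin{equation} \label{frames}
\Dbar(Gf) = G\,\dbar f, \qquad \partial(G^*w) = G^* Dw, \qquad \det G = e^{-\Lambda\varphi/2} > 0 ,
\end{equation}
where the last formula uses that $B$ is nilpotent.

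On the unit circle, the combination $T = \overline z\,\Dbar - zD$ involves only tangential differentiation.
In fact
\begin{equation} \label{T-def}
T = i\,\partial_\theta + H, \qquad
H = \overline z\,\Gamma + z\,\Gamma^* = (\partial_r\varphi) S - \tfrac12 e^\varphi(\overline z B + zB^*) .
\end{equation}
The matrix $H$ is Hermitian. Its trace is $\frac{\Lambda}{2}\partial_r\varphi$, so \eqref{liouville} and the
divergence theorem give
\begin{equation} \label{trace-H}
\oint \tr H = -2\pi W .
\end{equation}
This is how the area will enter our estimates.

\begin{proposition} \label{p.energy}
For every smooth $w = (w_m,\ldots,w_\ell)$ on $\overline\DD$,
\begin{equation} \label{energy}
4\int_\DD |\Dbar w|^2\,dx = 4\int_\DD |Dw|^2\,dx + \Lambda\|w_m\|^2 + 2\oint \langle Tw,w\rangle .
\end{equation}
\end{proposition}

\begin{proof}
We first compute the commutator $[\Dbar,D] = -\partial\Gamma - \dbar\Gamma^* - [\Gamma,\Gamma^*]$. From the
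definition of $\Gamma$ and the relation $[S,B]=B$,
\begin{align*}
\partial\Gamma + \dbar\Gamma^* &= 2(\partial\dbar\varphi) S
 - \tfrac12 e^\varphi\bigl((\partial\varphi) B + (\dbar\varphi) B^*\bigr) , \\
[\Gamma,\Gamma^*] &= \tfrac12 e^\varphi\bigl((\partial\varphi) B + (\dbar\varphi) B^*\bigr)
 + \tfrac14 e^{2\varphi}(BB^* - B^*B) .
\end{align*}
Since $\partial\dbar\varphi = -\frac14 e^{2\varphi}$, it follows from \eqref{algebra} that
$$
[\Dbar,D] = \tfrac14 e^{2\varphi}(2S + B^*B - BB^*) = \tfrac14 \Lambda e^{2\varphi}P_m .
$$
Next, \eqref{operators} gives the product rules
$$
\partial\langle a,b\rangle = \langle Da,b\rangle + \langle a,\Dbar b\rangle, \qquad
\dbar\langle a,b\rangle = \langle \Dbar a,b\rangle + \langle a,Db\rangle .
$$
Consequently
$$
\partial\langle \Dbar w,w\rangle - \dbar\langle Dw,w\rangle
= |\Dbar w|^2 - |Dw|^2 - \tfrac14\Lambda e^{2\varphi}|w_m|^2 .
$$
We integrate over $\DD$, using $\int_\DD \partial g\,dx = \frac12\oint \overline z g$ and
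$\int_\DD \dbar g\,dx = \frac12\oint zg$. The left side gives $\frac12\oint\langle Tw,w\rangle$, and
\eqref{energy} follows.
\end{proof}

The same calculation with $\Gamma = 0$ shows that a scalar function $f$ satisfies
$2\int_\DD (|\dbar f|^2 - |\partial f|^2)\,dx = \oint i(\partial_\theta f)\overline f$. Since
$|\nabla f|^2 = 2|\partial f|^2 + 2|\dbar f|^2$, we record for later use that
\begin{equation} \label{scalar}
\int_\DD |\nabla f|^2\,dx = 4\int_\DD |\dbar f|^2\,dx - \oint i(\partial_\theta f)\overline f
= 4\int_\DD |\partial f|^2\,dx + \oint i(\partial_\theta f)\overline f .
\end{equation}

\subsection{The boundary operator} \label{subsec:boundary}

To control the last term of \eqref{energy} we diagonalize $T$. The Neumann problem will require a modified
matrix $H$, so we do this in some generality. We write $\wind g$ for the winding number of a nonvanishing
function $g$ on the circle, and $\hat\psi(n)$ for the coefficient of $e^{in\theta}$ in the Fourier series of
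$\psi$.

\begin{proposition} \label{p.floquet}
Let $H$ be a smooth Hermitian $p\times p$ matrix function on the circle that satisfies \eqref{trace-H}, and
let $I\subset\RR$ be a half-open interval of length one. Then there are numbers
$\alpha_1,\ldots,\alpha_p\in I$ and a smooth unitary matrix function $\Phi$ on the circle such that
\begin{equation} \label{winding}
\wind\det\Phi = -W - \sum_{j=1}^p\alpha_j ,
\end{equation}
and such that for every smooth $\psi$ with values in $\CC^p$,
\begin{equation} \label{diagonal}
\oint \bigl\langle (i\partial_\theta + H)\Phi\psi,\Phi\psi\bigr\rangle
= 2\pi\sum_{j=1}^p\sum_{n\in\mathbb Z}(\alpha_j - n)\,|\hat\psi_j(n)|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $U(\theta)$ solve $iU' + HU = 0$, with $U(0)$ the identity. Then $U$ is unitary, and
$\det U(\theta) = \exp\bigl(i\int_0^\theta\tr H\bigr)$. Choose an orthonormal basis $v_1,\ldots,v_p$ such that
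$U(2\pi)v_j = e^{2\pi i\alpha_j}v_j$ with $\alpha_j\in I$. Let $\Phi$ have the columns
$$
\Phi_j(\theta) = e^{-i\alpha_j\theta}U(\theta)v_j .
$$
They are smooth, $2\pi$-periodic, and orthonormal at each $\theta$. Formula \eqref{winding} follows from our
expression for $\det U$ and \eqref{trace-H}. Formula \eqref{diagonal} holds because $e^{in\theta}\Phi_j$ is an
eigenfunction of $i\partial_\theta + H$ with eigenvalue $\alpha_j - n$.
\end{proof}

We will also use two standard facts about Toeplitz operators. Let $L^2_+$ and $L^2_-$ be the subspaces of
$L^2(\partial\DD;\CC^p)$ spanned by the Fourier modes $n\ge0$ and $n\le-1$ respectively, and let $\Pi_\pm$ be
the associated projections. Suppose $M$ is a smooth, invertible $p\times p$ matrix function on the circle.

\begin{itemize}
\item The operator $\psi\mapsto\Pi_\pm(M\psi)$ is Fredholm on $L^2_\pm$, and its index (the dimension of the
kernel minus the codimension of the range) is
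\begin{equation} \label{index}
\mp\wind\det M .
\end{equation}
This is the index formula of Gohberg and Krein \cite{GK}; see also \cite{BS}.

\item If $\psi\in L^2_\pm$ and $\Pi_\pm(M\psi)$ is smooth, then $\psi$ is smooth. Indeed,
$\Pi_\mp(M\psi)$ is always smooth, because the Fourier coefficients of $M$ decay rapidly. So $M\psi$ is
smooth, and therefore $\psi$ is too.
\end{itemize}

Finally, we recall that a smooth function on the circle with only modes $n\ge0$ extends to a holomorphic
function that is smooth on $\overline\DD$. Likewise, one with only modes $n\le0$ has a smooth antiholomorphic
extension.

\subsection{The proof of Theorem \ref{t.smooth}} \label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{t.smooth}]
There are four steps. The first two concern the Dirichlet problem and the last two the Neumann problem.
\medskip

\noindent {\sc Step 1:} Take $m=1$, so that our vectors have $\ell$ components. Apply Proposition
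\ref{p.floquet} to the matrix $H$ in \eqref{T-def}, with $I=(0,1]$. Call a smooth vector-valued function $w$ on
$\overline\DD$ \emph{admissible} if its boundary values have the form $\Phi\psi$, where $\psi$ has only modes
$n\le0$. By \eqref{diagonal}, an admissible $w$ satisfies
\begin{equation} \label{positive-boundary}
\oint\langle Tw,w\rangle \ge 0, \quad \mbox{with equality only if $w=0$ on $\partial\DD$.}
\end{equation}
Let $V$ be the complex span of the Dirichlet eigenfunctions with eigenvalue at most $\Lambda$. Its elements
are smooth on $\overline\DD$. We claim that
\begin{equation} \label{claim}
\mbox{if $u\in V$, $w$ is admissible, and $\Dbar w = \tfrac12 e^\varphi u\,e_1$, then $w=0$ and $u=0$.}
\end{equation}

For such $u$ and $w$, the identity \eqref{energy} reads
\begin{equation} \label{lower}
\|u\|^2 = \Lambda\|w_1\|^2 + 4\int_\DD|Dw|^2\,dx + 2\oint\langle Tw,w\rangle .
\end{equation}
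On the other hand, by \eqref{comp-Dbar} the first component of the equation for $w$ says that
$2\dbar(e^\varphi w_1) = e^{2\varphi}u$. We multiply by $\overline u$ and integrate by parts. Since $u$
vanishes on $\partial\DD$, there are no boundary terms, either here or in \eqref{scalar}. Thus
$$
\|u\|^2 = -2\int_\DD e^\varphi w_1\,\overline{\partial u}\,dx
\le \|w_1\|\Bigl(\int_\DD|\nabla u|^2\,dx\Bigr)^{1/2} \le \sqrt\Lambda\,\|w_1\|\,\|u\| ,
$$
where the last inequality uses that $u \in V$. So $\|u\|^2\le\Lambda\|w_1\|^2$. Comparing this with
\eqref{lower} and using \eqref{positive-boundary}, we find that $Dw=0$ in $\DD$ and $w=0$ on $\partial\DD$. By
\eqref{frames}, $G^*w$ is then an antiholomorphic function that vanishes on the boundary. Hence $w=0$, and
therefore $u=0$. This proves \eqref{claim}.
\medskip

\noindent {\sc Step 2:} We now count the conditions needed to solve the equation in \eqref{claim}. For each
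$u\in V$, choose a smooth $f_u$ on $\overline\DD$ with
$$
\dbar f_u = \tfrac12 e^\varphi u\,G^{-1}e_1 .
$$
(One can take the Cauchy transform of a smooth, compactly supported extension of the right side.) By making this
choice on a basis of $V$, we arrange that $f_u$ depends linearly on $u$. Define an operator on $L^2_-$ by
$$
\mathcal T\chi = \Pi_-\bigl(zG^{-1}\Phi\chi\bigr) .
$$

Suppose that $\mathcal T\chi = \Pi_-(f_u|_{\partial\DD})$ for some $\chi\in L^2_-$ and $u\in V$. Then $\chi$ is
smooth, and $\psi = z\chi$ has only modes $n\le0$. Moreover $G^{-1}\Phi\psi - f_u$ has no negative modes, so it
is the trace of a smooth holomorphic function $h$. Set $w = G(f_u+h)$. This function equals $\Phi\psi$ on
$\partial\DD$, so it is admissible. By \eqref{frames} it satisfies $\Dbar w = \frac12 e^\varphi u\,e_1$. We
conclude from \eqref{claim} that $u=0$ and $\chi=0$.

This has two consequences. Taking $u=0$, we see that $\mathcal T$ is injective. Taking $u$ arbitrary, we see
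that $u\mapsto\Pi_-(f_u|_{\partial\DD})$ induces an injection of $V$ into the cokernel of $\mathcal T$.
Therefore $\dim V$ is at most minus the index of $\mathcal T$. Since $\det G>0$, formulas \eqref{index} and
\eqref{winding} give
\begin{equation} \label{dirichlet-count}
N_D(\Lambda) \le -\wind\det\bigl(zG^{-1}\Phi\bigr) = W - \sum_{j=1}^\ell(1-\alpha_j) \le W .
\end{equation}
This is the first inequality of the theorem.
\medskip

\noindent {\sc Step 3:} From now on we take $m=0$, so that our vectors have $\ell+1$ components. Suppose $w$ is
smooth on $\overline\DD$ and $Dw=0$. We shall use $f=w_0$ as a test function for the Neumann problem. By
\eqref{comp-Dbar} we have $(\Dbar w)_0 = \dbar f$. Discarding the other components of $\Dbar w$ in
\eqref{energy} gives
$$
4\int_\DD|\dbar f|^2\,dx \le \Lambda\|f\|^2 + 2\oint\langle Tw,w\rangle .
$$
In view of \eqref{scalar}, it follows that
\begin{equation} \label{neumann-first}
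\int_\DD|\nabla f|^2\,dx - \Lambda\|f\|^2
\le 2\oint\langle Tw,w\rangle - \oint i(\partial_\theta f)\overline f .
\end{equation}

The last term can be absorbed by rescaling one component. Let $R = \diag(\sqrt2,1,\ldots,1)$, and write $w=Rv$
on $\partial\DD$. Then
$$
\langle i\partial_\theta w,w\rangle = \langle i\partial_\theta v,v\rangle
+ \tfrac12\, i(\partial_\theta f)\overline f ,
$$
so \eqref{neumann-first} becomes
\begin{equation} \label{neumann-second}
\int_\DD|\nabla f|^2\,dx - \Lambda\|f\|^2 \le 2\oint\bigl\langle(i\partial_\theta + RHR)v,v\bigr\rangle .
\end{equation}
By \eqref{T-def}, the diagonal entry of $H$ in position $0$ vanishes. Therefore $RHR$ has the same trace as
$H$, and it too satisfies \eqref{trace-H}.
\medskip

\noindent {\sc Step 4:} Apply Proposition \ref{p.floquet} to $RHR$, with $I=(-1,0]$, and let $\Phi$ and
$\alpha_1,\ldots,\alpha_{\ell+1}$ now denote the resulting objects. Consider the space
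$$
K = \bigl\{\psi\in L^2_+ \, : \, \Pi_+\bigl(\overline z\,G^*R\Phi\psi\bigr) = 0\bigr\} .
$$
Its dimension is at least the index of the Toeplitz operator that defines it. Since $\det(G^*R)>0$, formulas
\eqref{index} and \eqref{winding} give
\begin{equation} \label{neumann-count}
\dim K \ge -\wind\det\bigl(\overline z\,G^*R\Phi\bigr) = W + \sum_{j=1}^{\ell+1}(1+\alpha_j) > W .
\end{equation}

Each $\psi\in K$ is smooth, and $G^*R\Phi\psi$ has only modes $n\le0$. Let $h$ be its antiholomorphic
extension, and set $w=(G^*)^{-1}h$. Then $Dw=0$ by \eqref{frames}, and $w=R\Phi\psi$ on $\partial\DD$. So
\eqref{neumann-second} applies with $v=\Phi\psi$. Since $\alpha_j\le0$ and $\psi$ has only modes $n\ge0$, the
right side of \eqref{neumann-second} is nonpositive by \eqref{diagonal}. Thus
$$
\int_\DD|\nabla w_0|^2\,dx \le \Lambda\|w_0\|^2 .
$$

It remains to check that the linear map $\psi\mapsto w_0$ is injective. If $w_0=0$, then \eqref{comp-D} and the
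positivity of $b_0,\ldots,b_{\ell-1}$ show successively that $w_1,\ldots,w_\ell$ vanish. Hence $\psi=0$. The
min-max principle now gives $N_N(\Lambda)\ge\dim K>W$.
\end{proof}

\section{Accounting for rough boundaries} \label{sec:rough}

In a shape optimization problem one should not assume that the competitors are smooth. We therefore extend
Theorem \ref{t.smooth} to the following two classes:
\begin{itemize}
\item $\mathcal A_D$ consists of the nonempty open sets $\Omega\subsetneq\Sph$ whose components are all simply
connected;
\item $\mathcal A_N$ consists of the simply connected domains $\Omega$ that are not dense in $\Sph$ and for
which the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact.
\end{itemize}
Both classes contain every simply connected Lipschitz domain other than $\Sph$ itself.

\begin{theorem} \label{t.general}
Let $k$ and $\ell$ be positive integers.
\begin{enumerate}
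\item[(a)] If $\Omega\in\mathcal A_D$ and $\ell(\ell+1)\le4\pi k/|\Omega|$, then
$\lambda_k(\Omega)\ge\ell(\ell+1)$.
\item[(b)] If $\Omega\in\mathcal A_N$ and $\ell(\ell+1)\ge4\pi k/|\Omega|$, then
$\mu_k(\Omega)\le\ell(\ell+1)$.
\end{enumerate}
\end{theorem}

One point deserves attention before we begin. In Section \ref{sec:design} we will use part (b) when its
hypothesis holds with equality. Approximating $\Omega$ from inside would then lose a little area, and with
it an entire eigenvalue. We compensate for this by applying a M\"obius transformation.

\begin{proof}[Proof of Theorem \ref{t.general}]
As usual, let $\Lambda=\ell(\ell+1)$.
\medskip

\noindent {\sc Step 1:} To prove (a), suppose that $\lambda_k(\Omega)<\Lambda$. Then the Rayleigh quotient is
less than $\Lambda$ on some $k$-dimensional subspace of $C_c^\infty(\Omega)$. The supports of its elements lie in
one compact set, which meets only finitely many components $\Omega_i$. Each $\Omega_i$ is the conformal image of
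$\DD$ or $\CC$. Taking the images of sufficiently large, relatively compact concentric disks, we obtain
domains $\Omega_i'\Subset\Omega_i$ that cover the compact set. Theorem \ref{t.smooth} applies to each of them,
so
$$
k \le \frac{\Lambda}{4\pi}\sum_i|\Omega_i'| < \frac{\Lambda}{4\pi}|\Omega| .
$$
This contradicts the hypothesis of (a).
\medskip

\noindent {\sc Step 2:} Turning to (b), we construct the approximating metrics. Use stereographic projection
from a point outside $\overline\Omega$. Then $\Omega$ becomes a bounded planar domain $F(\DD)$, with $F$
conformal, and its area element pulls back to $\rho\,dx$ with $\rho = 4|F'|^2/(1+|F|^2)^2$.

For $a\in\CC$ and $t>0$, the spherical area of the image of $\Omega$ under $\zeta\mapsto(\zeta-a)/t$ is
$$
A(a,t) = \int_\DD\frac{4t^2\,|F'|^2}{(t^2+|F-a|^2)^2}\,dx .
$$
This function is real analytic, and differentiation under the integral shows that it solves the elliptic
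equation $\Delta_aA + \partial_t^2A - t^{-1}\partial_tA = 0$. It is not constant, since it tends to $0$ as
$t\to\infty$. By the strong maximum principle and analyticity, it has no local maximum. So there are points
$(a_n,t_n)\to(0,1)$ with $A(a_n,t_n)>A(0,1)=|\Omega|$. We can then choose $s_n<1$, with $s_n\to1$, so that the
densities
$$
\rho_n(z) = \frac{4t_n^2s_n^2\,|F'(s_nz)|^2}{\bigl(t_n^2+|F(s_nz)-a_n|^2\bigr)^2}
$$
satisfy $\int_\DD\rho_n\,dx>|\Omega|$. Each $\rho_n$ has the form $e^{2\varphi}$ with $\varphi$ as in
\eqref{liouville}, and $\rho_n\to\rho$ locally uniformly in $\DD$.

By Theorem \ref{t.smooth} and the hypothesis of (b), the metric $\rho_n|dz|^2$ has at least $k+1$ Neumann
eigenvalues in $[0,\Lambda]$. Let $f_{n,0},\ldots,f_{n,k}$ be associated eigenfunctions, orthonormal in
$L^2(\rho_n\,dx)$. Then
\begin{equation} \label{approx-energy}
\int_\DD\Bigl|\nabla\sum_j c_jf_{n,j}\Bigr|^2dx \le \Lambda\sum_j|c_j|^2 \quad\mbox{for all } c\in\CC^{k+1} .
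\end{equation}
The densities $\rho_n$ have a uniform positive lower bound on $\{|z|<1/2\}$, so these functions are bounded
in $H^1(\DD)$. After passing to a subsequence, $f_{n,j}\to f_j$ weakly in $H^1(\DD)$ and strongly in $L^2(\DD)$.
\medskip

\noindent {\sc Step 3:} We must show that no mass is lost at $\partial\DD$. The compactness assumed in the
definition of $\mathcal A_N$ implies the Poincar\'e inequality on $\Omega$. Applying it first to bounded
functions and then, by truncation, to all of $H^1(\DD)$, we see that composition with $F$ identifies
$H^1(\Omega)$ with $H^1(\DD)$, with equivalent norms. So $H^1(\DD)$ embeds compactly in $L^2(\rho\,dx)$. Since
$\rho$ is comparable to $|F'|^2$, it follows that
$$
\delta(r) := \sup_{\|f\|_{H^1(\DD)}\le1}\ \int_{r<|z|<1}|f|^2|F'|^2\,dx \to 0 \quad\mbox{as } r\to1 .
$$
Now $|F'|^2$ is subharmonic. Therefore, writing $p_s$ for the Poisson kernel normalized to have integral one,
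$$
\rho_n(z) \le C|F'(s_nz)|^2 \le C\int_0^{2\pi}p_{s_n}(\tau)\,|F'(e^{i\tau}z)|^2\,d\tau
$$
with $C$ independent of $n$. Rotations preserve the norm of $H^1(\DD)$, so
$$
\int_{r<|z|<1}|f|^2\rho_n\,dx \le C\,\delta(r)\,\|f\|_{H^1(\DD)}^2 \quad\mbox{for all $n$ and all $f\in H^1(\DD)$.}
$$
Together with the locally uniform convergence of $\rho_n$, this shows that $f_0,\ldots,f_k$ are orthonormal in
$L^2(\rho\,dx)$. They also satisfy \eqref{approx-energy}, by weak lower semicontinuity. Hence
$\mu_k(\Omega)\le\Lambda$.
\end{proof}

\begin{remark} \label{r.planar}
Theorem \ref{t.general} contains the non-strict form of the results of \cite{TW1,TW2}. Let $\omega$ be a
bounded, simply connected planar domain, and let $\Omega_\eps \subset \Sph$ be the inverse stereographic image of
$\eps\omega$. It is isometric to $\omega$ with the metric $4\eps^2(1+\eps^2|z|^2)^{-2}|dz|^2$. By the min-max
principle, $\lambda_k(\Omega_\eps)|\Omega_\eps|\to\lambda_k(\omega)|\omega|$ as $\eps\to0$. Fix $k$. For each
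large $\ell$ we can choose $\eps$ so that $\ell(\ell+1)|\Omega_\eps|=4\pi k$, with $\eps\to0$ as
$\ell\to\infty$. Part (a) then gives $\lambda_k(\omega)|\omega|\ge4\pi k$. If $H^1(\omega)$ embeds compactly in
$L^2(\omega)$, part (b) gives $\mu_k(\omega)|\omega|\le4\pi k$ in the same way.
\end{remark}

\section{The shape optimization problem} \label{sec:design}

We now fix the area to be $2\pi$ and consider the problems
\begin{equation} \label{design}
\inf\bigl\{\lambda_k(\Omega) : \Omega\in\mathcal A_D,\ |\Omega|=2\pi\bigr\} \quad\mbox{and}\quad
\sup\bigl\{\mu_k(\Omega) : \Omega\in\mathcal A_N,\ |\Omega|=2\pi\bigr\} .
\end{equation}

\begin{theorem} \label{t.hemisphere}
Let $k\ge1$. If $k$ has the form \eqref{triangular}, then the hemisphere solves both problems in
\eqref{design}, and both optimal values equal $2k$. For every other $k$ it solves neither problem; in fact it is
then beaten by arbitrarily small smooth perturbations of itself.
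\end{theorem}

We prove the first assertion in Section \ref{subsec:optimal} and the second in Section \ref{subsec:others}. Both
proofs use the spectrum of $\Sph_+=\{x_3>0\}$, which we now recall. Let $\theta$ denote the longitude. The
spherical harmonics of degree $\ell$ have a basis $Y_\ell^q$, $|q|\le\ell$, in which $Y_\ell^q$ depends on $\theta$
through the factor $e^{iq\theta}$. This function is even or odd in $x_3$ according to the parity of $\ell-q$. The
odd harmonics are the Dirichlet eigenfunctions of $\Sph_+$, and the even ones are its Neumann eigenfunctions. So
$\ell(\ell+1)$ has Dirichlet multiplicity $\ell$ and Neumann multiplicity $\ell+1$. With the notation
$k_\ell=\ell(\ell+1)/2$, this means that
\begin{align}
\lambda_k(\Sph_+) &= \ell(\ell+1) \quad\mbox{for } k_{\ell-1}<k\le k_\ell , \label{hemi-D} \\
\mu_k(\Sph_+) &= \ell(\ell+1) \quad\mbox{for } k_\ell\le k<k_{\ell+1} . \label{hemi-N}
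\end{align}
Thus the triangular indices lie at the top of each Dirichlet cluster and at the bottom of each Neumann cluster.

\subsection{Optimality of the hemisphere for triangular indices} \label{subsec:optimal}

\begin{proof}[Proof of the first assertion of Theorem \ref{t.hemisphere}]
If $k=k_\ell$ and $|\Omega|=2\pi$, then $4\pi k/|\Omega| = 2k = \ell(\ell+1)$. So both parts of Theorem
\ref{t.general} apply. Combined with \eqref{hemi-D} and \eqref{hemi-N}, they give
$$
\lambda_k(\Omega)\ge2k=\lambda_k(\Sph_+) \ \mbox{ for } \Omega\in\mathcal A_D, \qquad
\mu_k(\Omega)\le2k=\mu_k(\Sph_+) \ \mbox{ for } \Omega\in\mathcal A_N ,
$$
as asserted.
\end{proof}

\begin{remark}
The case $\ell=2$ says that $\lambda_3(\Omega)\ge6$ for every $\Omega\in\mathcal A_D$ of area $2\pi$. The class
$\mathcal A_D$ includes disconnected sets, such as unions of disjoint caps, so the hemisphere is being compared
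with these as well.
\end{remark}

\subsection{The remaining indices} \label{subsec:others}

For the other indices, we look for a perturbation that moves all but one of the eigenvalues in a cluster in
the favorable direction.

\begin{proof}[Proof of the second assertion of Theorem \ref{t.hemisphere}]
Fix $\ell\ge1$ and let $\Lambda=\ell(\ell+1)$. In this proof $\oint$ denotes integration over the equator. Given
a smooth real function $h(\theta)$ with mean zero, let
$$
\Omega_\eps = \{x\in\Sph : x_3>-\eps h(\theta)\} .
$$
For small $\eps$ this is a smooth, simply connected domain. Its area is exactly $2\pi$, because the area element of
the sphere is $dx_3\,d\theta$.

We first recall how a multiple eigenvalue splits. Pull $\Omega_\eps$ back to $\Sph_+$ by the map
$(x_3,\theta)\mapsto(x_3-\eps h(\theta)\eta(x_3),\theta)$, where $\eta$ is a smooth cutoff equal to $1$ near $0$
and to $0$ near $1$. The resulting quadratic forms depend analytically on $\eps$. By first-order perturbation
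theory \cite[Chapter VII]{Kat}, the eigenvalues issuing from $\Lambda$ have the form
$\Lambda+\eps\sigma_j+o(\eps)$. The $\sigma_j$ are the eigenvalues of the Hermitian form $q$ on the unperturbed
eigenspace that is obtained by differentiating the pullback of $\int_{\Omega_\eps}(|\nabla u|^2-\Lambda|u|^2)$ at
$\eps=0$. The boundary moves with outward normal velocity $h$. So an integration by parts using
\eqref{helmholtz} gives Hadamard's formula
\begin{equation} \label{hadamard}
q(u) = \oint h\,\bigl(|\nabla u|^2-\Lambda|u|^2-2|\partial_\nu u|^2\bigr) .
\end{equation}

Our choices of $h$ are built from
$$
d(\theta) = 1+2\sum_{n=1}^\ell\cos 2n\theta .
$$
This function has mean one. Moreover $\oint d\,P=2\pi P(0)$ for every trigonometric polynomial $P$ whose
frequencies are even and at most $2\ell$ in absolute value.

Consider the Dirichlet problem, and take $h=1-d$. For $u$ in the eigenspace, let $g=\partial_\nu u$ on the equator.
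The frequencies of $g$ all have the same parity and are at most $\ell$ in absolute value, and $g\ne0$ unless $u=0$.
So \eqref{hadamard} becomes
$$
q(u) = -\oint h|g|^2 = -\oint|g|^2+2\pi|g(0)|^2 .
$$
This is negative definite on the subspace where $g(0)=0$. Hence at least $\ell-1$ of the $\ell$ numbers $\sigma_j$
are negative. By \eqref{hemi-D}, for small $\eps>0$ we have
$$
\lambda_k(\Omega_\eps)<\lambda_k(\Sph_+) \quad\mbox{whenever } k_{\ell-1}<k<k_\ell .
$$

For the Neumann problem, take $h=d-1$, and let $f$ be the trace of $u$ on the equator. Once again the frequencies of
$f$ have the same parity and are at most $\ell$ in absolute value, and $f\ne0$ unless $u=0$. Now \eqref{hadamard}
becomes
$$
q(u) = \oint\bigl(\Lambda|f|^2-|f'|^2\bigr)+2\pi\bigl(|f'(0)|^2-\Lambda|f(0)|^2\bigr) .
$$
The integral is at least $(\Lambda-\ell^2)\oint|f|^2$. So $q$ is positive definite on the subspace where $f(0)=0$,
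and at least $\ell$ of the $\ell+1$ numbers $\sigma_j$ are positive. By \eqref{hemi-N}, for small $\eps>0$ we have
$$
\mu_k(\Omega_\eps)>\mu_k(\Sph_+) \quad\mbox{whenever } k_\ell<k<k_{\ell+1} .
$$
Every positive integer that is not triangular lies strictly between two consecutive triangular numbers, so all
the remaining indices have been covered.
\end{proof}

\subsection{The limits of the method} \label{subsec:limits}

Three natural questions are not answered by our analysis.

The first is whether simple connectivity is needed. We used it to reduce the boundary to a single circle, on which
each of the phases $\alpha_j$ enters \eqref{dirichlet-count} and \eqref{neumann-count} with a favorable sign. We
have no substitute for this when $\Omega$ has holes. By the argument of Remark \ref{r.planar}, extending Theorem
\ref{t.general} to such domains would prove P\'olya's conjecture in the plane without any topological hypothesis.

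The second is uniqueness. If equality holds in the Dirichlet part of Theorem \ref{t.smooth}, then
\eqref{dirichlet-count} forces every $\alpha_j$ to equal $1$; in other words, the matrix $U(2\pi)$ in the proof of
Proposition \ref{p.floquet} is the identity. This is a strong restriction on the boundary curve. We expect that the
hemisphere is the only smooth optimizer for each triangular index, but we have not proved it.

The third concerns the rounding in Theorem \ref{t.general}. The complement of a small cap shows that it cannot be
omitted in general. It may be unnecessary for domains contained in a hemisphere. Our proof does not reach that
case, since it relies on the ladder ending exactly, with $b_\ell=0$. For other values of $\Lambda$, cutting off the
ladder leaves a second undifferentiated term in \eqref{energy}, and we do not know how to control it without loss.

\end{document}
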